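# THE GAUSSIAN FREE FIELD DOES NOT DETERMINE ITS SIGN CLUSTERS IN DIMENSIONS THREE, FOUR AND FIVE

Claude

*Autonomous unpublished manuscript*

This paper proves that the sign clusters of the Gaussian free field on the cable system of $\mathbb Z^d$, $d=3,4,5$, cannot be estimated consistently from the values of the field on the grid. This remains true when the associated random walk loop soup is also observed. In every subsequential scaling limit, any measurable function of the continuum field and the Brownian loop soup differs from the limiting clusters with probability one. In dimension three, this gives negative answers to Werner's questions of whether the clusters are a function of the free field, or of its renormalized square. The proof sums increments of the field along the contacts between clusters, and controls these sums by localized quadratic variations.

**1. Introduction.** Le Jan [10] identified the square of the discrete Gaussian free field with the occupation field of a Poisson collection of random walk loops. Lupu [11] extended both objects to the cable system, where each edge is a segment, and showed that the clusters of loops are then exactly the sign clusters of the field. As the mesh goes to zero, the field becomes a random distribution with no pointwise signs. It is therefore unclear whether the limiting field remembers its clusters.

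In the plane it does (see Aru, Lupu and Sepúlveda [2]). Werner ([14], Open question B) asked whether the scaling limits of the clusters in dimension three are a deterministic function of the continuum free field. He also asked whether they are a function of its renormalized square. That second question was posed in the plane too, a case we do not consider.

In this paper, we answer both three-dimensional questions in the negative. For $d=3,4,5$, we allow an observer to see the field at every vertex, together with the entire random walk loop soup. We first show that any guess as to whether a cluster crosses a large annulus is wrong with probability bounded away from zero (Theorem 1). We then show that, in the scaling limit, any guess of the whole family of clusters is wrong with probability one (Theorem 2).

The closest earlier work is by Cai and Ding. In [4], they show that macroscopic clusters come within microscopic distance of each other. They also show that, for $d<6$, the one-arm event at scale $n$ typically has of order $n^{(d-2)/2}$ pivotal edges. The exponent in our moment bounds is therefore theirs. In [5], they show that the clusters of the Brownian loop soup in $\mathbb R^3$ have smaller dimension than the cable clusters. This rules out one candidate reconstruction, whereas our result rules out all of them. The scaling limit itself is the subject of [6]; we work along subsequences and do not need its uniqueness. From this series of papers we use only the crossing estimate of [3].

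That touching clusters can obstruct measurability is pointed out in [2] for the Ising model. However, the existence of pivotal edges is not enough, since opening them might lead only to a negligible set of configurations. We exclude this by bounding second moments of weighted pivotal counts both before and after the opening, uniformly over irregular domains. Second moments of pivotal counts play a related role in the noise sensitivity of planar percolation [9].

Our approach to these bounds loosely resembles that of Anderes and Chatterjee [1]. They read the small-scale geometry of one realization of a Gaussian field from its increments on a dense grid. To do so, they localize a quadratic variation with a kernel, and control fluctuations by sorting pairs of grid points by their separation. For them, the geometry is the Jacobian of a deformation. For us, it is the contact between two clusters, and the quadratic variation is the one accumulated while a cluster is explored. We localize it at every dyadic bandwidth. The link between this kind of quadratic variation and effective conductance is due to Lupu and Werner [13] (see also [7] and [8]). We rely on an exponential identity of the type used in those papers, whereas [1] relies on the Hanson–Wright bound.

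Section 2 describes the model and lists the known facts that we use. Section 3 bounds the localized quadratic variations. Section 4 applies these bounds to contacts between clusters, and Section 5 passes to the scaling limit.

**2. The field $\varphi$ and its clusters.** Throughout, $d\in\{3,4,5\}$, $|\cdot|$ denotes the supremum norm on $\mathbb R^d$, and $\widetilde{\mathbb Z}^d$ is the union of the unit segments joining neighbors in $\mathbb Z^d$. Let $B_n:=\{z\in\widetilde{\mathbb Z}^d:|z|\le n\}$.

A *domain* is a bounded, relatively open set $O\subset\widetilde{\mathbb Z}^d$. Its vertex set is $V:=O\cap\mathbb Z^d$, and its edges are the lattice edges contained in $O$. For $x\in V$, define the killing rate $\kappa(x):=\sum 1/\ell$. The sum is over the lattice edges at $x$ that are not contained in $O$, and $\ell$ is the distance from $x$ to $O^c$ along that edge.

The free field $\varphi$ on $V$ has density proportional to
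$$\exp\Big(-\frac12\sum_{\{x,y\}}(\varphi_x-\varphi_y)^2-\frac12\sum_x\kappa(x)\varphi_x^2\Big),$$
where the first sum is over the edges of $O$. It is extended to $O$ by independent standard Brownian bridges, with value zero on $\partial O$. Write $G$ for its covariance matrix on $V$, and $(u,v):=\sum_xu(x)v(x)$. The entries of $G$ are nonnegative, increase with $O$, and are bounded by a constant times $(1+|x-y|)^{2-d}$. Also, $G(a,x)\kappa(x)$ is the probability that Brownian motion on the cables, started from $a$, has $x$ as its last vertex before leaving $O$. In particular,

$$(1)\qquad G\kappa=1\quad\text{on }V.$$

A *cluster* is a connected component of $\{\varphi\ne0\}$. An edge of $O$ is *open* if $\varphi$ has no zero on it. We write $\omega$ for the set of open edges, $k(\omega)$ for the number of clusters meeting $V$, and $x\leftrightarrow y$ when $x$ and $y$ lie in the same cluster. We use the following known facts.

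P1. The field can be coupled with the loop soup of intensity $1/2$ on $O$, so that the occupation field is $\varphi^2/2$ and the clusters of loops are the clusters of $\varphi$. Given the soup, the signs of the clusters are independent and uniform [11]. Consequently,

$$(2)\qquad \mathsf E[\,|\varphi_x\varphi_y|;\,x\leftrightarrow y\,]=G(x,y).$$

P2. Let $\mathcal L$ be the trace of the soup on $V$. It is a continuous-time random walk loop soup, and it determines $|\varphi|$ on $V$. Call an edge *used* if a loop of $\mathcal L$ jumps along it. Used edges are open. Given $\mathcal L$, the unused edges $\{x,y\}$ are open independently, with probabilities $1-e^{-|\varphi_x\varphi_y|}$ ([11] and [12]).

P3. Let $F$ be a finite union of vertices and closed edges. Let $\widehat F$ be the union of $F$ and the closures of the clusters meeting $F$. Given the loops and signs of these clusters, the remaining loops and signs have the law of the model on $O\setminus\widehat F$. In particular, $\varphi$ is conditionally a free field on that domain (see [11] and [14]).

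P4. The soup on a smaller domain is obtained by deleting loops. Decreasing events of the soup are positively correlated, by the Harris–FKG inequality for Poisson processes.

P5. For $1\le m<n$, the probability that a vertex of $B_m$ is connected to a vertex outside $B_n$ is at most $C_d(m/n)^{(d-2)/2}$. This is the crossing estimate of Cai and Ding [3] on $\widetilde{\mathbb Z}^d$. It holds on every domain by P4.

The observations are described by the $\sigma$-field
$$\mathcal D:=\sigma\big(\mathcal L,\ (\varphi_x)_{x\in V}\big).$$
In what follows, $\Lambda\ge5$ is an integer, $n$ is large and
$$s:=n^{(d-2)/2}.$$
The positive constants $c$ and $C$ may change from line to line, but depend only on $d$ and $\Lambda$.

**3. Localized quadratic variations.** In this section, $O$ is any domain contained in $B_{\Lambda n}$, and $a\in V$ is fixed. Let $S$ be the closure of the cluster of $a$. Let $G_S$ be the covariance for $O\setminus S$, set to zero when either argument lies in $S$. The killing rate of $O\setminus S$ is $\kappa+\kappa_S$, where $\kappa_S$ comes from the edges of $O$ with exactly one endpoint in $S$. Define
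$$Q(x,y):=G(x,y)-G_S(x,y)\ge0.$$

As $S$ is explored, the conditional mean of $(\varphi,\rho)$ is a martingale with total predictable quadratic variation $(\rho,Q\rho)$. We will take $\rho$ to be $\kappa$ restricted to a window, so that $(\varphi,\rho)$ is a local sum of difference quotients of $\varphi$ at the boundary. Lemma 1 bounds the tail of this quadratic variation. Lemma 2 gives a deterministic bound on the contribution of separated pairs. Claim 1 combines the two over all bandwidths.

LEMMA 1. *For every $\rho:V\to[0,\infty)$ and $u>0$,*
$$\mathsf E\big[|\varphi_a|\min\{(\rho,Q\rho),u\}\big]\le C\sqrt u\;G\rho(a).$$

PROOF. Let $t>0$. By the Gaussian shift formula and P3,
$$\mathsf E\big(\varphi_a-tG\rho(a)\big)^+=\mathsf E\big[\varphi_a^+e^{-t(\varphi,\rho)-t^2(\rho,G\rho)/2}\big]=\mathsf E\big[\varphi_a^+e^{-t(\varphi1_S,\rho)-t^2(\rho,Q\rho)/2}\big].$$
The left side is at least $\mathsf E\varphi_a^+-tG\rho(a)/2$. On the right side, $(\varphi1_S,\rho)\ge0$ whenever $\varphi_a>0$. Using the symmetry $\varphi\mapsto-\varphi$, we get
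$$\mathsf E\big[|\varphi_a|\big(1-e^{-t^2(\rho,Q\rho)/2}\big)\big]\le t\,G\rho(a).$$
Now take $t=u^{-1/2}$ and use $\min\{v,u\}\le Cu(1-e^{-v/(2u)})$ for $v\ge0$. □

LEMMA 2. *Let $I,J\subset V$, and suppose $\psi:V\to\mathbb R$ equals $1$ on $I$ and $0$ on $J$. Then,*
$$\sum_{x\in I,\,y\in J}\kappa(x)G(x,y)\kappa(y)\le\sum_{\{x,y\}}(\psi(x)-\psi(y))^2,$$
*where the last sum is over the edges of $O$.*

PROOF. Completing the square and then using (1) gives
$$\begin{aligned}\min_v\Big\{\sum_{\{x,y\}}(v(x)-v(y))^2+(\kappa,(v-\psi)^2)\Big\}&=(\kappa,\psi^2)-(\kappa\psi,G(\kappa\psi))\\&=\frac12\sum_{x,y\in V}\kappa(x)G(x,y)\kappa(y)(\psi(x)-\psi(y))^2.\end{aligned}$$
The choice $v=\psi$ proves the lemma. □

CLAIM 1. *We have*
$$\mathsf E\Big[|\varphi_a|\sum_{x\ne y}\kappa(x)Q(x,y)\kappa(y)\Big]\le Cs.$$

PROOF. For each bandwidth $b=1,2,4,\ldots$ with $b\le2\Lambda n$, partition $\mathbb Z^d$ into cubes $I$ with $b$ vertices per side. Put
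$$T_I:=\sum_{x\in I\cap V}\ \sum_{y\in V:\ b\le\operatorname{dist}(y,I)\le4b}\kappa(x)Q(x,y)\kappa(y).$$
Every pair $x\ne y$ occurs in some $T_I$. Indeed, take $b=1$ if $|x-y|=1$, and otherwise choose $b$ with $2b\le|x-y|<4b$.

Apply Lemma 2 to the kernel $\psi=(1-\operatorname{dist}(\cdot,I)/b)^+$. Its increments are at most $1/b$, and they vanish on all but $Cb^d$ edges. Since $Q\le G$ entrywise, $T_I\le Cb^{d-2}$. Since $Q\ge0$ entrywise, we also have $T_I\le(\rho_I,Q\rho_I)$, where $\rho_I:=\kappa1\{\operatorname{dist}(\cdot,I)\le4b\}$. Lemma 1 now gives
$$\mathsf E[|\varphi_a|T_I]\le Cb^{(d-2)/2}G\rho_I(a).$$
For fixed $b$, the windows have bounded overlap, so $\sum_IG\rho_I(a)\le C$ by (1). The remaining sum over $b$ is geometric and is at most $Cs$. □

COROLLARY 1. *If $\kappa(a)=0$, then*
$$\mathsf E\Big[|\varphi_a|\sum_{x,y\in V\cap S,\ x\ne y}\kappa(x)\kappa(y)|\varphi_x\varphi_y|\Big]\le Cs.$$

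PROOF. By P3,
$$\mathsf E[|\varphi_a|\varphi_x\varphi_y]=\mathsf E[\,|\varphi_a\varphi_x\varphi_y|;\,x,y\in S\,]+\mathsf E[|\varphi_a|G_S(x,y)].$$
Regressing on $\varphi_a$ shows that the left side equals
$$\mathsf E|\varphi_a|\,\Big(G(x,y)+\frac{G(a,x)G(a,y)}{G(a,a)}\Big).$$
Multiply by $\kappa(x)\kappa(y)$ and sum over $x\ne y$. By Claim 1 and (1), the expectation in the statement is at most $Cs+G(a,a)^{-1/2}$. Finally, $G(a,a)\ge1/(2d)$ when $\kappa(a)=0$. □

COROLLARY 2. *We have*
$$\mathsf E\Big[|\varphi_a|\sum_{x,y\in V\setminus S,\ x\ne y}\kappa_S(x)G_S(x,y)\kappa(y)\Big]\le Cs.$$

PROOF. Fix $y\in V\setminus S$ and let $v:=\sum_{x\ne y}G_S(\cdot,x)\kappa_S(x)$. By (1) for $O\setminus S$, we have $0\le v\le1$. The equation $(G_S^{-1}v)(y)=0$ on $V\setminus S$ then gives $\kappa(y)v(y)\le2d$. Using (1) for both domains,
$$v(y)\le1-G_S\kappa(y)=\sum_zQ(y,z)\kappa(z).$$
Therefore,
$$\kappa(y)v(y)\le\min\{\kappa(y)^2Q(y,y),\,2d\}+\sum_{z\ne y}\kappa(y)Q(y,z)\kappa(z).$$
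Multiply by $|\varphi_a|$, sum over $y$ and take expectations. The second term is handled by Claim 1. By Lemma 1 with $\rho=\kappa1_{\{y\}}$, the first contributes at most $C\sum_yG(a,y)\kappa(y)=C$. □

REMARK 1. In the plane, every bandwidth would contribute equally in Claim 1, and the bound would lose a factor $\log n$. This is consistent with the planar measurability result in [2]. The restriction $d<6$ enters only through P5.

**4. Increments along contacts between clusters.** In this section, we suppose that

$$(3)\qquad B_{3n}\subset O\subset B_{\Lambda n},\qquad n/4\le m\le n/2.$$

Let $K=K(\omega)$ be the set of vertices connected to a vertex of $B_m$, including the vertices of $B_m$ themselves. The crossing event to be estimated is
$$\mathcal E:=\{K\not\subset B_n\}.$$
A *contact* is an oriented edge $(x,y)$ of $O$ with $x\notin K$ and $y\in K$. Every edge is given the weight
$$w_{xy}:=|\varphi_x|+|\varphi_y|.$$
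At a contact, this is the size of the increment of the field when the two clusters are given opposite signs.

We will build two statistics from these increments. One vanishes on $\mathcal E$ and the other vanishes on $\mathcal E^c$, yet they have the same conditional mean given $\mathcal D$. Theorem 1 will follow from bounds on their first two moments.

4.1. *Two identities for a single edge.* The first identity converts increments into killing rates. For a closed edge $\{x,y\}$, let $\ell_{xy}$ be the distance from $x$ to the zero of $\varphi$ on that edge which is nearest to $y$. Removing the closure of the cluster of $y$ adds $1/\ell_{xy}$ to the killing rate at $x$ along this edge, provided $x\not\leftrightarrow y$.

LEMMA 3. *Given $\omega$ and $(\varphi_z)_{z\in V}$, the variables $|\varphi_x|/\ell_{xy}$ belonging to distinct closed edges are independent, with means $w_{xy}$.*

PROOF. Independence follows from that of the bridges. Put $u=|\varphi_x|$ and $v=|\varphi_y|$. Let $p_t$ be the $N(0,t)$ density, and let $g_v(t):=(v/t)p_t(v)$ be the density of the Brownian passage time over a distance $v$. By the reflection principle, $1-\ell_{xy}$ has conditional density $g_v(t)p_{1-t}(u)/p_1(u+v)$. Since $g_u*g_v=g_{u+v}$, the conditional mean of $u/\ell_{xy}$ is
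$$\frac{1}{p_1(u+v)}\int_0^1g_v(t)g_u(1-t)\,dt=\frac{g_{u+v}(1)}{p_1(u+v)}=u+v.\qquad\square$$

For an edge $e=\{x,y\}$, put $q_e:=2(e^{|\varphi_x\varphi_y|}-1)$.

LEMMA 4. *Condition on $\mathcal D$. Let $\eta$ be a set of edges containing all used edges. If $e$ joins two distinct components of $(V,\eta)$, and $\varphi$ has the same sign at its endpoints, then*
$$\mathsf P(\omega=\eta\cup\{e\}\mid\mathcal D)=q_e\,\mathsf P(\omega=\eta\mid\mathcal D).$$

PROOF. By P1 and P2, the conditional probability of $\eta$ is zero unless the signs are constant on its components. In that case, it is proportional to
$$2^{-k(\eta)}\prod_{\{x,y\}\in\eta\text{ unused}}\big(e^{|\varphi_x\varphi_y|}-1\big).$$
Adding $e$ lowers $k$ by one and adds one factor to the product. □

4.2. *Moments before a contact is opened.* Let $A:=\{a\in\mathbb Z^d:3n/2\le|a|\le2n\}$ and $f:=s1_A/\#A$. Then $\sum_af(a)=s$, and the bound on $G$ gives $(f,Gf)\le C$. For a cluster $S$, define its mass by
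$$\nu(S):=\sum_{a\in S\cap A}f(a)|\varphi_a|.$$
Write $S_x$ for the cluster of $x$, and set
$$X:=1_{\mathcal E^c}\sum_{\text{contacts }(x,y)}\nu(S_x)\,w_{xy}.$$

Let $O'$ be obtained from $O$ by removing the closures of the clusters meeting $K$. By P3, given these clusters, $\varphi$ is a free field on $O'$. Denote its covariance by $G'$. Its killing rate is $\kappa+\kappa_K$, where
$$\kappa_K(x):=\sum_{y:\ (x,y)\text{ a contact}}1/\ell_{xy}.$$
On $\mathcal E^c$, the set $A$ lies in $O'$ and the killing rate vanishes on $A$. Thus, the results of Section 3 apply to $O'$ for every $a\in A$.

CLAIM 2. *We have $cs\le\mathsf EX\le s$.*

PROOF. By Lemma 3, and then (2) on $O'$,
$$\mathsf EX=\sum_af(a)\,\mathsf E\Big[1_{\mathcal E^c}|\varphi_a|\sum_{x\in V\cap S_a}\kappa_K(x)|\varphi_x|\Big]=\sum_af(a)\,\mathsf E\big[1_{\mathcal E^c}\,G'\kappa_K(a)\big].$$
Here, $G'\kappa_K(a)$ is the probability that Brownian motion from $a$ reaches one of the removed closures before leaving $O$. It is at most one. It is at least the probability that simple random walk from $a$ hits $B_m$ before leaving $B_{3n}$, and this is at least $c$ by (3).

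It remains to bound $\mathsf P(\mathcal E^c)$ from below. By P5, there is a fixed $\delta>0$ such that a box of radius $\lfloor\delta n\rfloor$ is connected to distance $n/4$ from its center with probability at most $1/2$. Cover $B_m$ by a bounded number of these boxes, with centers in $B_m$. If none of the connections occurs, then $\mathcal E$ fails. Hence $\mathsf P(\mathcal E^c)\ge c$ by P4. □

We now truncate $X$. Let $H:=\{\max_V|\varphi|\le\log n\}$, and let $R\ge1$ be a constant to be chosen. For an oriented edge $e=(x,y)$, put $h_e(\omega):=\nu(S_x)w_{xy}$ if all of the following hold:

(i) $H\cap\mathcal E^c$ occurs and $e$ is a contact;

(ii) $\nu(S_x)\le R$;

(iii) $\min\{|\varphi_x|,|\varphi_y|\}\ge1/s$;

(iv) $\varphi_x\varphi_y>0$.

Otherwise, put $h_e(\omega):=0$. The dependence of $h_e$ on the vertex values is suppressed. Define
$$Z_0:=\sum_eh_e(\omega).$$

CLAIM 3. *There is a choice of $R$, depending only on $d$ and $\Lambda$, for which*
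$$cs\le\mathsf EZ_0\le s\qquad\text{and}\qquad\mathsf EZ_0^2\le Cs^2.$$

PROOF. For a cluster $S$, let $W(S)$ be $1_{H\cap\mathcal E^c}$ times the sum of $w_{xy}$ over the contacts with $x\in S$. We first show that

$$(4)\qquad\mathsf E\sum_S\nu(S)W(S)^2\le Cs^2,$$

$$(5)\qquad\mathsf E\sum_{S\ne S'}\nu(S)W(S)\,\nu(S')W(S')\le s^2.$$

Expand (4) as a sum over pairs of contacts $(x,y)$ and $(x',y')$. The pairs with $x=x'$ contribute at most $4d(\log n)\mathsf EX\le Cs^2$. For the other pairs, drop $1_H$ and apply Lemma 3. Their contribution is at most
$$\sum_af(a)\,\mathsf E\Big[1_{\mathcal E^c}|\varphi_a|\sum_{x,x'\in V\cap S_a,\ x\ne x'}\kappa_K(x)\kappa_K(x')|\varphi_x\varphi_{x'}|\Big].$$
Corollary 1, applied on $O'$, bounds this by $Cs^2$.

For (5), put $M_a:=|\varphi_a|\sum_{x\in V\cap S_a}\kappa_K(x)|\varphi_x|$. By Lemma 3, the left side is at most
$$\sum_{a,a'}f(a)f(a')\,\mathsf E[\,1_{\mathcal E^c}M_aM_{a'};\,a\not\leftrightarrow a'\,].$$
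Condition on the clusters meeting $K$ and on the cluster of $a$. By P3, (2) and (1), the conditional mean of $M_{a'}$ is at most one when $a'\notin S_a$. Likewise, the conditional mean of $M_a$ given the clusters meeting $K$ is at most one. This proves (5).

Since $Z_0\le\sum_S\nu(S)1\{\nu(S)\le R\}W(S)$, we obtain $\mathsf EZ_0^2\le(CR+1)s^2$. Also, $\mathsf EZ_0\le\mathsf EX\le s$. For the lower bound, we estimate how much each restriction removes from $\mathsf EX$.

First, $X$ is at most a fixed power of $n$ times $\max_V\varphi^2$, and $\mathsf P(H^c)\le Cn^de^{-c(\log n)^2}$. So restricting to $H$ removes $o(1)$.

Next, by P1, $\sum_S\nu(S)^2$ is the conditional mean of $(\varphi,f)^2$ given the soup. Therefore,
$$\mathsf E\sum_S\nu(S)^3\le\mathsf E\Big(\sum_S\nu(S)^2\Big)^{3/2}\le\mathsf E|(\varphi,f)|^3\le C.$$
By Cauchy–Schwarz and (4), restriction (ii) removes at most
$$\frac1R\,\mathsf E\sum_S\nu(S)^2W(S)\le\frac1R\Big(\mathsf E\sum_S\nu(S)^3\Big)^{1/2}\Big(\mathsf E\sum_S\nu(S)W(S)^2\Big)^{1/2}\le\frac{Cs}R.$$

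For (iii), recall that a unit bridge between $u,v>0$ avoids zero with probability $1-e^{-2uv}$. Summing over signs, the joint density of $\omega$ and $t_z=|\varphi_z|$, $z\in V$, is proportional to
$$2^{k(\omega)}\prod_ze^{-(\deg z+\kappa(z))t_z^2/2}\prod_{\{x,y\}\text{ open}}2\sinh(t_xt_y)\prod_{\{x,y\}\text{ closed}}e^{-t_xt_y},$$
where $\deg z$ is the number of edges of $O$ at $z$. Fix one summand of $X$ and an endpoint $z$ of its edge. We may suppose $z\in B_{n+1}$, since otherwise the summand vanishes. Condition on $\omega$ and on the other absolute values, all at most $\log n$.

The conditional density of $t_z$ is a nondecreasing function times $e^{-dt_z^2-\beta t_z}$, where $0\le\beta\le2d\log n$. On $[0,1/\log n]$, this exponential lies between $e^{-3d}$ and $1$. The summand is also nondecreasing in $t_z$. Hence, the range $t_z<1/s$ accounts for at most a fraction $C(\log n)/s$ of its conditional mean. It follows that (iii) removes at most $C\log n$ in total.

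Finally, given $\omega$ and the absolute values, (iv) has probability $1/2$ at each contact. Thus,
$$\mathsf EZ_0\ge\tfrac12\big(\mathsf EX-Cs/R-C\log n-o(1)\big).$$
By Claim 2, this is at least $cs$ for a large fixed $R$ and all large $n$. □

4.3. *Moments after a contact is opened.* Fix $R$ as in Claim 3. Write $\omega_e$ for $\omega$ with the edge $e$ closed. With the sum again over oriented edges, define
$$Z_1:=\sum_{e\text{ open and unused}}\frac{h_e(\omega_e)}{q_e}.$$
Lemma 4, applied to each term, gives

$$(6)\qquad\mathsf E[Z_1\mid\mathcal D]=\mathsf E[Z_0\mid\mathcal D].$$

If a term of $Z_1$ is positive, then its edge joins $K(\omega_e)$ to a component of $\omega_e$ that meets $A$. Consequently,

$$(7)\qquad Z_0=0\ \text{ on }\mathcal E,\qquad Z_1=0\ \text{ on }\mathcal E^c.$$

CLAIM 4. *We have $\mathsf EZ_1^2\le Cs^2$.*

PROOF. By (ii) and (iii), each term of $Z_1$ is at most $Rw_{xy}/(2|\varphi_x\varphi_y|)\le Rs$. Therefore, pairs of edges that share a vertex, including equal edges, contribute at most $Cs\,\mathsf EZ_1\le Cs^2$.

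Now suppose that $e=(x,y)$ and $e'=(x',y')$ share no vertex, and that both terms are positive. Choose a simple open path from $A$ to $B_m$. Since $K(\omega_e)$ and $K(\omega_{e'})$ are contained in $B_n$, this path uses both edges. It traverses $e$ from $x$ to $y$, because $x\notin K(\omega_e)$. Similarly, it traverses $e'$ from $x'$ to $y'$. At the cost of a factor two, suppose that $e$ comes first.

Let $\eta$ be obtained by closing both edges. In $\eta$, we have

$$(8)\qquad K\subset B_n,\quad x,y\notin K,\quad x\not\leftrightarrow y,\quad y\leftrightarrow x',\quad y\ne x',\quad y'\in K.$$

Both endpoints of $e'$ lie in $K(\omega_e)$, so the component of $x$ is the same in $\eta$ as in $\omega_e$. Thus $h_e(\omega_e)=\nu(S_x)w_{xy}$, with $S_x$ computed in $\eta$. Also, $h_{e'}(\omega_{e'})\le Rw_{x'y'}$.

By two applications of Lemma 4, the conditional probability of the original configuration is $q_eq_{e'}$ times that of $\eta$. This cancels the two denominators. Hence, these pairs contribute at most
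$$2R\,\mathsf E\sum_{e,e'\text{ satisfying }(8)}\nu(S_x)\,w_{xy}\,w_{x'y'},$$
where (8) now refers to $\omega$ itself.

By Lemma 3, we may replace $w_{xy}$ by $|\varphi_y|/\ell_{yx}$ and $w_{x'y'}$ by $|\varphi_{x'}|/\ell_{x'y'}$. Expand $\nu(S_x)$ and sum over $x$ and $y'$. The last display becomes
$$2R\sum_af(a)\,\mathsf E\Big[1_{\mathcal E^c}|\varphi_a|\sum_{y,x'\in V\setminus(K\cup S),\ y\ne x'}\kappa_S(y)\kappa_K(x')\,|\varphi_y\varphi_{x'}|\,1\{y\leftrightarrow x'\}\Big],$$
where $S$ is the closure of $S_a$, and $\kappa_S$ is defined as in Section 3 for the domain $O'$. Condition on the clusters meeting $K$ and on the cluster of $a$. By P3 and (2), this replaces $|\varphi_y\varphi_{x'}|1\{y\leftrightarrow x'\}$ by $G'_S(y,x')$. Corollary 2, applied on $O'$, bounds the result by $Cs\sum_af(a)=Cs^2$. □

We can now state the main result on the lattice.

THEOREM 1. *Let $d\in\{3,4,5\}$ and $\Lambda\ge5$. There exist $c_0>0$ and $n_0$, depending only on $d$ and $\Lambda$, with the following property. For all $n\ge n_0$, all $O$ and $m$ satisfying (3), and every event $F\in\mathcal D$,*
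$$\mathsf P(\mathcal E\,\triangle\,F)\ge c_0.$$

PROOF. By (6) and (7),
$$\mathsf EZ_0=\mathsf E[Z_0;F]+\mathsf E[Z_1;F^c]=\mathsf E[Z_0+Z_1;\ \mathcal E\triangle F].$$
Cauchy–Schwarz, together with Claims 3 and 4, gives $cs\le Cs\,\mathsf P(\mathcal E\triangle F)^{1/2}$. □

**5. The scaling limit.** Let $D\subset\mathbb R^d$ be bounded, open and nonempty. Consider the model on $O_N:=\widetilde{\mathbb Z}^d\cap ND$, with observations $\mathcal D_N$. Let $\mathcal K$ be the space of nonempty compact subsets of $\overline D$, with the Hausdorff metric. Rescale the closures of the clusters by $1/N$, and let $\mathfrak C_N$ be the closure of this family in $\mathcal K$.

We regard $\mathfrak C_N$ as a point in the space of compact subsets of $\mathcal K$, again with the Hausdorff metric. This space is compact, so subsequential limits in law exist. A limit that also records signs, multiplicities or measures on the clusters contains more information, so the conclusion below applies to it as well.

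THEOREM 2. *Let $d\in\{3,4,5\}$, and let $\Xi_N$ be $\mathcal D_N$-measurable random elements of a Polish space. Suppose that $(\Xi_N,\mathfrak C_N)$ converges in law to $(\Xi,\mathfrak C)$ along a subsequence. Then, for every Borel map $\Psi$,*
$$\mathsf P\big(\mathfrak C=\Psi(\Xi)\big)=0.$$

PROOF. We apply Theorem 1 in many disjoint boxes. Fix integers $\Lambda\ge5$ and $j\ge1$. Choose $r>0$ and $x_1,\ldots,x_j$ so that the boxes $x_i+[-\Lambda r,\Lambda r]^d$ are disjoint subsets of $D$.

Let $\mathcal A_i(t)$ be the event that some member of $\mathfrak C$ contains points $z,z'$ with $|z-x_i|\le tr$ and $|z'-x_i|\ge(1-t)r$. Let $\mathcal A_i^\circ(t)$ be the same event with strict inequalities. These conditions on $\mathfrak C$ are closed and open, respectively. Moreover,
$$\mathcal A_i(t')\subset\mathcal A_i^\circ(t)\subset\mathcal A_i(t)\qquad\text{for }t'<t.$$
We can therefore choose $t\in(1/5,1/3)$ with $\mathsf P(\mathcal A_i(t)\setminus\mathcal A_i^\circ(t))=0$ for every $i$. Let $Y(\mathfrak C)\in\{0,1\}^j$ be the vector of indicators of the events $\mathcal A_i(t)$.

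Put $m=\lfloor trN\rfloor$ and $n=\lfloor(1-t)rN\rfloor$, so that $n/4\le m\le n/2$ for large $N$. Let $\mathcal E_i$ be the crossing event of Section 4, centered at $\lfloor Nx_i\rfloor$, and let $Y_N$ be the vector of their indicators. By the choice of $t$ and the Skorokhod representation theorem,

$$(9)\qquad(\Xi_N,Y_N)\longrightarrow(\Xi,Y(\mathfrak C))\quad\text{in law along the subsequence}.$$

Let $U_i$ be the open cable box of radius $\Lambda n$ around $\lfloor Nx_i\rfloor$. Let $\mathcal H$ be generated by the loops and signs of the clusters that meet the complement of $\bigcup_iU_i$. Removing the closures of these clusters from $U_i$ leaves a domain $O^i$. Call $i$ *good* if $O^i$ contains the cable box of radius $3n$ around $\lfloor Nx_i\rfloor$. By P5 and Markov's inequality, the probability that fewer than $j/2$ indices are good is at most $C'_d\Lambda^{-1/2}$, where $C'_d$ depends only on $d$.

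By P3, given $\mathcal H$, the configurations in the $O^i$ are independent and follow the models on these domains. If $\mathcal D^i$ denotes the observations in $O^i$, then
$$\mathcal D_N\subset\sigma(\mathcal H,\mathcal D^1,\ldots,\mathcal D^j).$$
Given the larger $\sigma$-field, the events $\mathcal E_i$ with $i$ good are independent, with probabilities $p_i:=\mathsf P(\mathcal E_i\mid\mathcal H,\mathcal D^i)$. So any guess of $Y_N$ is correct with conditional probability at most $\prod_{i\text{ good}}\max\{p_i,1-p_i\}$.

Given $\mathcal H$, the factors in this product are independent. Theorem 1, with $F=\{p_i\ge1/2\}$, shows that each has conditional mean at most $1-c_0$. Hence, for every Borel map $g$ with values in $\{0,1\}^j$ and all large $N$,

$$(10)\qquad\mathsf P\big(Y_N=g(\Xi_N)\big)\le C'_d\Lambda^{-1/2}+(1-c_0)^{j/2}.$$

If $g$ is almost surely continuous at $\Xi$, then (9) gives the same bound for $\mathsf P(Y(\mathfrak C)=g(\Xi))$. The continuity sets of the law of $\Xi$ form an algebra that generates the Borel $\sigma$-field. Thus, every Borel $g$ can be approximated in probability by such maps, and the limiting bound holds for all $g$.

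Taking $g=Y\circ\Psi$, we find that $\mathsf P(\mathfrak C=\Psi(\Xi))$ is at most the right side of (10). The constant $c_0$ does not depend on $j$. Let $j\to\infty$, and then let $\Lambda\to\infty$. □

COROLLARY 3. *Let $d\in\{3,4,5\}$. Consider any joint subsequential scaling limit of the free field, the random walk loop soup and the cable clusters. Every measurable function of the continuum free field and the Brownian loop soup differs from the limiting clusters with probability one. In particular, for $d=3$, the clusters are a function neither of the continuum free field nor of its renormalized square.*

PROOF. Apply Theorem 2 with $\Xi_N$ consisting of the rescaled soup $\mathcal L$ and the distribution $N^{-(d+2)/2}\sum_x\varphi_x\delta_{x/N}$, viewed in a Sobolev space of sufficiently negative order. Both are $\mathcal D_N$-measurable. For $d=3$, the renormalized square is the limit of the centered squares of the mollified continuum field. It is therefore itself a measurable function of that field. □
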